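\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\kbar}{\overline{k}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sP}{\mathsf P}
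\newcommand{\sB}{\mathsf B}

\begin{document}

\title[Regular components over tame algebras]
{Regular components in Auslander--Reiten quivers of tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 16G70; Secondary 16G60, 11T23}
\keywords{Auslander--Reiten quiver, regular component, tame algebra, finite Fourier transform, complexity}

\begin{abstract}
Let $A$ be a tame algebra over an algebraically closed field. We prove that every regular component of its Auslander--Reiten quiver is a stable tube or has shape $\ZZ A_\infty^\infty$ or $\ZZ D_\infty$. In particular, an algebra with a regular component $\ZZ A_\infty$ is wild. No assumption is made on the quiver, the relations or the characteristic. The main step bounds the change in the top of an indecomposable module under the Auslander--Reiten translation. It is proved over finite fields, by Fourier analysis on the set of submodules of an injective module. We also obtain linear bounds for the growth of translates, and a version of the classification over perfect fields.
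\end{abstract}

\maketitle

\section{Introduction}

The Auslander--Reiten quiver $\Gamma_A$ of a finite-dimensional algebra $A$ records the indecomposable modules and the irreducible morphisms between them \cite{ARS}. One wants to know how many connected components it has, what they look like, and how both answers reflect the representation type. Chang and Tang \cite{CT} have recently shown that a representation-infinite algebra over a perfect field has infinitely many components. This paper determines the shapes of the regular components when the algebra is tame.

A component is \emph{regular} if it contains no projective or injective module, so all but finitely many components are regular. By theorems of Happel, Preiser and Ringel \cite{HPR} and of Zhang \cite{Zhang}, a regular component is a stable tube or has the form $\ZZ\Delta$. Many quivers $\Delta$ occur \cite{CBR}. The shape $\ZZ A_\infty$ is typical of wild algebras: all regular components of a connected wild hereditary algebra have this shape \cite{Ringel}, and so do the nonperiodic stable components of wild blocks of group algebras \cite{Erdmann}.

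For a tame algebra, Crawley-Boevey \cite{CB} proved that almost all indecomposable modules of each dimension lie in homogeneous tubes. This leaves out countably many modules, which can fill infinitely many components. Those components have been determined when the modules can be classified, for example for string algebras \cite{BR}, clans \cite{GP} and tame blocks \cite{ES}. The only regular components found there, besides tubes, are $\ZZ A_\infty^\infty$ and $\ZZ D_\infty$. This raises the following question, which to our knowledge has no answer in the literature.

\begin{question}
Can a tame algebra have a regular component of any other shape, and in particular one of shape $\ZZ A_\infty$?
\end{question}

We show that it cannot.

\begin{theorem}\label{thm:main}
Let $A$ be a tame algebra over an algebraically closed field.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every regular component of $\Gamma_A$ is a stable tube, or is isomorphic to $\ZZ A_\infty^\infty$ or $\ZZ D_\infty$.
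\item If $A$ is self-injective, then every infinite component of the stable Auslander--Reiten quiver is a stable tube, or is isomorphic to $\ZZ\Delta$ with $\Delta$ Euclidean, $A_\infty^\infty$ or $D_\infty$.
\end{enumerate}
\end{theorem}

By Drozd's dichotomy \cite{Drozd}, one regular component $\ZZ A_\infty$ therefore makes an algebra wild. This shape is the difficult one. Slow growth of translates is known to force $\Delta$ to be a Dynkin, Euclidean or infinite Dynkin diagram in various settings \cite{Zhang,KZ}, but arguments of that kind leave $A_\infty$ on the list. To remove it we use an estimate that does not depend on the size of the module. For a simple module $S$ and a nonzero module $M$, put
\[
\delta(S,M)=\dim\Ext^1_A(S,M)-\dim\Hom_A(M,S).
\]
Let $g(M)=1$ in characteristic zero. In characteristic $p>0$, let $g(M)$ be the largest power of $p$ dividing $\dim\soc M$.

\begin{theorem}\label{thm:estimate}
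Let $A$ be a tame algebra of Loewy length $L$ over an algebraically closed field. For every simple module $S$ and every indecomposable module $M$,
\[
|\delta(S,M)|\le 4L\,g(M).
\]
\end{theorem}

The number $\delta(S,M)$ is the change in the multiplicity of $S$ in the top when $M$ is replaced by $\tau^{-1}M$. We do not know whether the factor $g(M)$ is necessary. It does no harm in Theorem~\ref{thm:main}, but it is the reason for the case distinction in the next statement.

\begin{corollary}\label{cor:growth}
Let $A$ be a tame algebra over an algebraically closed field $k$, and let $M$ be indecomposable. Then $\dim\tau^nM=O(|n|)$ for $n\to\pm\infty$ in each of the following cases: $k$ has characteristic zero; $M$ lies in a regular component; $A$ is self-injective. In the last case every module has complexity at most two.
\end{corollary}

The bound on complexity was stated by Rickard \cite{Rickard}, but his proof has a gap. It has been recovered for finite group schemes \cite{Farnsteiner} and under finite generation hypotheses on cohomology \cite{BS,FW}. Here it comes from an elementary count, Proposition~\ref{prop:crude}.

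The classification extends to the fields considered in \cite{CT}.

\begin{theorem}\label{thm:perfect}
Let $k$ be a perfect field, and let $A$ be a finite-dimensional $k$-algebra such that $\kbar\otimes_kA$ is tame. Then every regular component of $\Gamma_A$ is a stable tube, or is isomorphic to $\ZZ\Delta$ with $\Delta$ one of $A_\infty^\infty$, $B_\infty$, $C_\infty$, $D_\infty$.
\end{theorem}

The proof of Theorem~\ref{thm:estimate} takes place over a finite field and has two parts. The first concerns a subspace $U$ of a module $E$ over a finite algebra. A Fourier transform replaces $U$ by subspaces of two smaller modules, at the cost of twisting by a character, and it preserves $\dim E-2\dim U$. When only simple modules remain, either the problem has very many orbits or it is a problem about a Dynkin or Euclidean quiver. In the second case $\dim E-2\dim U$ is small.

The second part views $M$ as a submodule of its injective envelope $F$. If $S$ has self-extensions, one cannot add or remove copies of $S$ freely, so this is not a subspace problem. We interpolate between $\dim\Hom_A(M,S)$ and $\dim\Ext^1_A(S,M)$ by self-adjoint operators $\sB_0,\dots,\sB_L$ on the space of functions on the submodules of $F$, one for each term of the socle series. These operators need not commute. However, each difference $\sB_i-\sB_{i-1}$ is diagonalized by subspace problems, and the first part bounds its eigenvalues.

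Several tools are borrowed. Fourier duality for representations of quivers over finite fields goes back to Kac \cite{Kac}, and counting modules together with an endomorphism is the method of \cite{Kac,Hua}. The use of a generic character to select absolutely indecomposable objects is due to Hausel, Letellier and Rodriguez-Villegas \cite{HLR}; an additive analogue is used in \cite{CBV}. The induction in Section~\ref{sec:twisted} is in the spirit of the little group method of Clifford and Mackey.

Section~\ref{sec:prelim} fixes notation and reduces the estimates to finite fields. Section~\ref{sec:twisted} treats twisted subspace problems, and Section~\ref{sec:finite} proves the estimates over finite fields. Theorems~\ref{thm:main} and~\ref{thm:estimate} and Corollary~\ref{cor:growth} are proved in Section~\ref{sec:closed}, and Theorem~\ref{thm:perfect} in Section~\ref{sec:base}.

\section{Preliminaries}\label{sec:prelim}

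Algebras and modules are finite-dimensional over a field $k$. Subalgebras contain the identity.

\subsection{Modules and Auslander--Reiten quivers}\label{subsec:AR}

Let $J=\rad A$. For a module $X$ put
\[
t(X)=\dim X/JX,\qquad s(X)=\dim\soc X,
\]
and let $I(X)$ be its injective envelope. Then
\begin{equation}\label{eq:topbound}
\dim X\le \dim A\cdot t(X),\qquad \dim X\le\dim A\cdot s(X).
\end{equation}
Since $t(X)=\dim\Hom_A(X,A/J)$ and $s(X)=\dim\Hom_A(A/J,X)$, both functions are additive on every almost split sequence whose end terms are not simple.

Let $X$ be indecomposable. We write $d(X)=\dim\End_A(X)/\rad\End_A(X)$. This number is constant on $\tau$-orbits, and it is the same at both ends of an arrow with trivial valuation. The Auslander--Reiten formula gives $\Ext^1_A(S,X)\simeq D\Hom_A(\tau^{-1}X,S)$ for simple $S$, because no nonzero map $\tau^{-1}X\to S$ factors through a projective module. So if $k$ is algebraically closed, then
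\begin{equation}\label{eq:deltatop}
t(\tau^{-1}X)-t(X)=\sum_S\delta(S,X)\dim S,
\end{equation}
where $S$ runs over the simple modules. We let $\nu(S,X)$ be the least $\nu\ge1$ such that $(\rad\End_A(X))^\nu$ annihilates $\Ext^1_A(S,X)$. Clearly $\nu(S,X)\le\dim X$.

We use the following structure theorem \cite{HPR,Zhang,Liu}. An infinite component of the stable Auslander--Reiten quiver is a stable tube if it contains a $\tau$-periodic module. Otherwise it is isomorphic to $\ZZ\Delta$ for a locally finite valued quiver $\Delta$ without oriented cycles. Regular components are infinite \cite[Chapter~VI]{ARS}.

\subsection{Tame algebras and finite fields}

Let $k$ be algebraically closed. The algebra $A$ is \emph{tame} if, for each $N$, finitely many $A$--$k[T]$-bimodules, free of rank $N$ over $k[T]$, have among their specializations all but finitely many indecomposable modules of dimension $N$. This includes the representation-finite algebras, and $A^{\mathrm{op}}$ is tame with $A$. We need Crawley-Boevey's theorem in the following form.

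\begin{theorem}[{\cite[Theorem~D]{CB}}]\label{thm:CB}
If $A$ is tame, then for each $N$ only finitely many indecomposable modules $X$ of dimension $N$, up to isomorphism, satisfy $\tau X\not\simeq X$.
\end{theorem}

The next lemma is a standard specialization argument.

\begin{lemma}\label{lem:specialize}
Let $A$ be tame, $M$ indecomposable, $S$ simple and $N\ge1$. There are a finite field $k_0$, a $k_0$-algebra $A_0$, an absolutely indecomposable $A_0$-module $M_0$ and an absolutely simple $A_0$-module $S_0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The Loewy length of $A$, the dimensions of $M$, $S$ and $I(M)$, and the numbers $g(M)$, $\delta(S,M)$, $\nu(S,M)$ equal the corresponding numbers for $(A_0,M_0,S_0)$.
\item As $\FF_q$ runs over the finite extensions of $k_0$, the algebra $\FF_q\otimes_{k_0}A_0$ has $O(q^N)$ isomorphism classes of modules of dimension at most $N$.
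\end{enumerate}
\end{lemma}

\begin{proof}
For $m\le N$ let $V_m$ be the variety of $m$-dimensional $A$-modules, and let
\[
I_m=\{(x,h)\in V_m\times\GL_m\mid hx=x\}.
\]
Taking direct sums of one-parameter families, we obtain a variety $Z$ of dimension at most $m$ and a morphism $\zeta:Z\to V_m$ whose image meets every orbit. Over the locus of $Z$ where $\dim\Aut\zeta(z)=a$, the triples $(z,h,u)$ with $h\in\GL_m$ and $u\in\Aut\zeta(z)$ form a variety of dimension at most $m+m^2+a$. The map $(z,h,u)\mapsto(h\zeta(z),huh^{-1})$ is constant on the sets $\{(z,hc,c^{-1}uc)\mid c\in\Aut\zeta(z)\}$, which have dimension $a$. The images of these maps cover $I_m$, so $\dim I_m\le m^2+m$.

Consider these inequalities for $m\le N$, the indecomposability of $M$, the simplicity of $S$, and the values of $s(M)$ and of the numbers in (i) other than $g(M)$. All are first-order conditions on finitely many structure constants. By the Lefschetz principle they can be realized over $\overline{\FF}_p$, where $p=\operatorname{char}k$ if this is positive, and $p$ is a sufficiently large prime otherwise. In the second case we take $p>\dim M$, so that $g(M)$ is preserved as well. The resulting data are defined over a finite field $k_0$. By Burnside's lemma, the number of isomorphism classes of $m$-dimensional modules over $\FF_q$ is $|I_m(\FF_q)|/|\GL_m(\FF_q)|=O(q^m)$.
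\end{proof}

\subsection{Equivariant functions and generic characters}

A \emph{character} of a finite group $G$ always means a homomorphism $\chi:G\to\mathbb C^\times$. If $G$ acts on a finite set $X$, it acts unitarily on complex functions on $X$ by $(hf)(x)=f(h^{-1}x)$. A function is \emph{$\chi$-equivariant} if $hf=\chi(h)f$ for all $h\in G$. A point of $X$, or its orbit, is \emph{$\chi$-good} if $\chi$ is trivial on its stabilizer. A $\chi$-equivariant function vanishes at all points that are not $\chi$-good. Each $\chi$-good orbit supports a nonzero $\chi$-equivariant function, which is unique up to a scalar.

Let $k=\FF_q$ have characteristic $p$, and let $R$ be a $k$-algebra. A character $\kappa$ of $R^\times$ of order prime to $p$ is \emph{$g$-generic} if the following holds: whenever $B\subseteq R$ is a subalgebra with $\kappa(B^\times)=1$, the algebra $\kbar\otimes_kB$ contains at most $g$ pairwise orthogonal nonzero idempotents. This property passes to the restriction of $\kappa$ to any subalgebra.

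\begin{lemma}\label{lem:generic}
Let $F\neq0$ be a module over a $k$-algebra $A$. Write $s(F)=gm$, where $g$ is a power of $p$ and $p\nmid m$, and assume that $m$ divides $q-1$. Let $\omega$ be a character of $k^\times$ of order $m$. Then
\[
\kappa(h)=\omega\bigl(\det(h|_{\soc F})\bigr)
\]
is a $g$-generic character of $\Aut_A(F)$. It is trivial on $B^\times$ for every local subalgebra $B\subseteq\End_A(F)$ with residue field $k$.
\end{lemma}

\begin{proof}
Suppose that $\kappa(B^\times)=1$. Write $1=\sum e_j$ with primitive orthogonal idempotents $e_j\in B$. By the Wedderburn--Malcev theorem, $e_jBe_j$ contains a copy $K_j$ of its residue field. The integer $w_j=\dim_{K_j}e_j\soc F$ is positive. For $x\in K_j^\times$, the value of $\kappa$ at $x+(1-e_j)$ is $\omega(N_{K_j/k}(x))^{w_j}$. The norm is surjective, so $m$ divides $w_j$. Therefore
\[
gm=\sum_j[K_j:k]w_j\ge m\sum_j[K_j:k].
\]
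The last sum is the maximal number of orthogonal nonzero idempotents of $\kbar\otimes_k B$. For the final assertion, $\kappa$ is trivial on $k^\times$ and on the $p$-group $1+\rad B$.
\end{proof}

\section{Twisted subspace problems}\label{sec:twisted}

In this section and the next, $k=\FF_q$ has characteristic $p$ and $q>2$. We fix a nontrivial additive character $\psi$ of $k$ and an even integer $n\ge2$. We write $\Gr(E)$ for the set of all subspaces of a vector space $E$.

\subsection{A Fourier basis}\label{subsec:fourier}

Let $E'\subseteq E$ be a subspace, and choose a complement $E''$, which we identify with $E/E'$. A subspace $U\subseteq E$ determines the subspace $U'=U\cap E'$, its projection $U''\subseteq E''$, and a linear map $u:U''\to E'/U'$ whose graph is $U/U'$. Every triple $(U',U'',u)$ comes from exactly one $U$.

Call $(\theta,U',U'')$ \emph{admissible} if $\theta:E'\to E''$ is linear, $U'\subseteq\ker\theta$ and $\im\theta\subseteq U''$. For such a triple, let $\varphi_{\theta,U',U''}$ be the function on $\Gr(E)$ with value $\psi(\tr(\theta u))$ at the subspace $(U',U'',u)$, and with value zero at the subspaces having another intersection or projection. For fixed $U'$ and $U''$ these are the additive characters of $\Hom_k(U'',E'/U')$. So the $\varphi_{\theta,U',U''}$ form a basis of the functions on $\Gr(E)$.

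For fixed $\theta$, we identify the admissible pairs $(U',U'')$ with the points $(U',\overline U)$ of $\Gr(\ker\theta)\times\Gr(\coker\theta)$, where $\overline U=U''/\im\theta$. The rank of $\theta$ cancels in the following identity:
\begin{equation}\label{eq:excess}
(\dim\ker\theta-2\dim U')+(\dim\coker\theta-2\dim\overline U)=\dim E-2(\dim U'+\dim U'').
\end{equation}

An automorphism $h$ of $E$ that preserves $E'$ has diagonal blocks $h',h''$ and a block $b:E''\to E'$. Put
\[
h\theta=h''\theta h'^{-1},\qquad c_\theta(h)=\psi\bigl(\tr(\theta h'^{-1}b)\bigr).
\]
Let $\sP_{E'}$ be the average of the operators $1+\xi\eta$ on functions on $\Gr(E)$, taken over all vectors $\xi\in E'$ and all functionals $\eta\in(E/E')^*$.

\begin{lemma}\label{lem:fourier}
With this notation, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $h\,\varphi_{\theta,U',U''}=c_\theta(h)^{-1}\varphi_{h\theta,\,h'U',\,h''U''}$.
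\item On the stabilizer of $\theta$, the function $c_\theta$ is a character of order dividing $p$.
\item $\sP_{E'}\varphi_{\theta,U',U''}=q^{-\rank\theta}\varphi_{\theta,U',U''}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The automorphism $h$ sends $(U',U'',u)$ to $(h'U',\,h''U'',\,h'uh''^{-1}+bh''^{-1})$. Pairing the last map with $h\theta$ gives $\tr(\theta u)+\tr(\theta h'^{-1}b)$. This proves (a), and (b) follows by applying (a) to a product. For (c), the element $1+\xi\eta$ acts on $\varphi_{\theta,U',U''}$ by the scalar $\psi(-\eta(\theta\xi))$. The average of this scalar over $\eta$ is $1$ if $\theta\xi=0$, and is $0$ otherwise.
\end{proof}

Now let a finite group $G$ act linearly on $E$, preserving $E'$, and let it also act on a finite set $Y$. A function $f$ on $\Gr(E)\times Y$ has a unique expansion
\[
f(U,y)=\sum_{\theta,U',U''}f_\theta(U',\overline U,y)\,\varphi_{\theta,U',U''}(U).
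\]
We call $f_\theta$ its \emph{$\theta$-component}. It is a function on $\Gr(\ker\theta)\times\Gr(\coker\theta)\times Y$. Let $G_\theta$ be the stabilizer of $\theta$.

\begin{corollary}\label{cor:component}
Let $\chi$ be a character of $G$. If $f$ is $\chi$-equivariant, then $f_\theta$ is $\chi c_\theta$-equivariant for $G_\theta$. Conversely, every $\chi c_\theta$-equivariant function $a$ is the $\theta$-component of a $\chi$-equivariant function $f$. One can choose $f$ so that its expansion involves only $G$-translates of the indices in the support of $a$.
\end{corollary}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:fourier}(a). For the converse, let $f^0$ have $\theta$-component $a$ and all other components zero. Take $f=|G_\theta|^{-1}\sum_{h\in G}\chi(h)^{-1}hf^0$.
\end{proof}

\subsection{A bound for small problems}

A \emph{twisted subspace problem} $(R,\chi;E_1,\dots,E_r)$ consists of a $k$-algebra $R$, a character $\chi$ of $\GL_n(R)$ of $p$-power order, and $R$-modules $E_1,\dots,E_r$. The group $R^\times$ acts on $\prod_i\Gr(E_i)$, and $\GL_n(R)$ acts on $\prod_i\Gr(E_i^n)$. The problem is \emph{small} if the second action has fewer than $q^{n^2/4}$ orbits that are $\chi$-good. We write $\chi_1$ for the character $h\mapsto\chi(\operatorname{diag}(h,1,\dots,1))$ of $R^\times$.

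Let $E'$ be a submodule of an $R$-module $E$, and let $\theta:E'\to E/E'$ be $k$-linear. The elements of $R$ commuting with $\theta$ form a subalgebra $R_\theta$. The stabilizer of $\theta$ in $R^\times$ is $R_\theta^\times$, and the stabilizer of $\theta^{\oplus n}$ in $\GL_n(R)$ is $\GL_n(R_\theta)$. Using the complement $(E'')^n$ in $E^n$, we have
\begin{equation}\label{eq:corner}
(c_{\theta^{\oplus n}})_1=c_\theta .
\end{equation}

\begin{proposition}\label{prop:subspace}
Let $(R,\chi;E_1,\dots,E_r)$ be small, and let $\kappa$ be a $g$-generic character of $R^\times$. If $(U_i)\in\prod_i\Gr(E_i)$ is $\chi_1\kappa$-good, then
\[
\Bigl|\sum_i(\dim E_i-2\dim U_i)\Bigr|\le4g .
\]
\end{proposition}

\begin{proof}
We use induction on $\sum_i(\dim E_i)^2$, discarding modules $E_i$ that are zero.

Suppose that some $E_i$, say $E_1$, has a nonzero proper submodule $E'$. Let $f$ be a nonzero $\chi_1\kappa$-equivariant function supported on the orbit of $(U_i)$. Choose $\theta$ and a point $z=(V',\overline V,V_2,\dots,V_r)$ with $f_\theta(z)\neq0$. Then $\dim V'+\dim V''=\dim U_1$, and $\dim V_i=\dim U_i$ for $i\ge2$. Consider the problem
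\[
(R_\theta,\ \chi c_{\theta^{\oplus n}};\ \ker\theta,\ \coker\theta,\ E_2,\dots,E_r).
\]
It is small, by the converse part of Corollary~\ref{cor:component} applied to $\GL_n(R)$. The point $z$ is $\chi_1c_\theta\kappa$-good, by the first part of that corollary applied to $R^\times$. The result now follows from \eqref{eq:excess}, \eqref{eq:corner} and induction.

We may thus assume that every $E_i$ is simple. Let $B\subseteq R$ be the subalgebra preserving all the $U_i$. It contains $\rad R$. The characters $\chi_1$ and $\kappa$ have coprime orders, so both are trivial on $B^\times$.

We claim that $\chi$ is trivial. The character $\chi_1$ factors through $(R/\rad R)^\times$, a product of general linear groups over fields with more than two elements. Its abelianization has order prime to $p$, so $\chi_1=1$. The group $\GL_n(R)$ is generated by the matrices $\operatorname{diag}(h,1,\dots,1)$ and the elementary matrices, and the latter are commutators because $q>2$. This proves the claim. Consequently $\GL_n(R)$ has fewer than $q^{n^2/4}$ orbits in all.

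Let $M_b(K)$ be a simple factor of $R/\rad R$, let $d=[K:k]$, and let $m$ be the number of modules $E_i$ belonging to this factor. Each of them has dimension $bd$. Counting only subspaces of half dimension in these $m$ modules $E_i^n$, we find at least
\[
\frac{q^{m(nbd)^2/4}}{|\GL_{nb}(K)|}\ \ge\ q^{n^2b^2d(md-4)/4}
\]
orbits. Hence $md\le4$.

Over $\kbar$, the factor $M_b(K)$ splits into $d$ matrix algebras with simple modules $Z_1,\dots,Z_d$, and each of the $m$ modules $E_i$ becomes $Z_1\oplus\dots\oplus Z_d$. The maps $\kbar\otimes U_i\to Z_j$ form a representation of the complete bipartite quiver with $m$ sources and $d$ sinks. Since $md\le4$, this quiver is Dynkin or Euclidean, unless $m=0$ and it has no arrows. Taking all simple factors together, we obtain a representation of a disjoint union of such quivers. Its endomorphism algebra is $\kbar\otimes(B/\rad R)$. As $\kappa$ is $g$-generic, it has at most $g$ indecomposable summands.

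Consider one summand, with dimensions $u_1,\dots,u_m$ at the sources and $z_1,\dots,z_d$ at the sinks, and put $v=\sum_jz_j$. The Tits form is at most $1$ on its dimension vector \cite{DR}. Therefore
\[
1\ \ge\ \sum_jz_j^2+\sum_iu_i^2-v\sum_iu_i\ \ge\ \sum_i\Bigl(u_i-\frac v2\Bigr)^2+v^2\Bigl(\frac1d-\frac m4\Bigr).
\]
The last term is nonnegative, so $\sum_i(v-2u_i)^2\le4$. Since $m\le4$, we get $|\sum_i(v-2u_i)|\le4$. Summing over the summands proves the proposition.
\end{proof}

\section{Estimates over finite fields}\label{sec:finite}

Let $A$ be an algebra of Loewy length $L$ over $k=\FF_q$. Let $S$ be an absolutely simple module and $M$ an absolutely indecomposable module. The main result of this section is the following.

\begin{proposition}\label{prop:finite}
Put $F=I(M)$ and $g=g(M)$. Assume that $s(M)/g$ divides $q-1$, and that $F^n$ has fewer than $q^{n^2/4}$ isomorphism classes of submodules. Then $|\delta(S,M)|\le4Lg$.
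\end{proposition}

\subsection{Operators attached to the socle series}

Let $0=F_0\subseteq F_1\subseteq\dots\subseteq F_L=F$ be the socle series, so that $JF_i\subseteq F_{i-1}$. Let $\mathcal S$ be the set of all submodules of $F$. For $W\in\mathcal S$ put $W_i=W\cap F_i$ and
\[
\mu_i(W)=\dim\Hom_A(S,F_i/W_i),\qquad \gamma_i(W)=\dim\Hom_A(W/W_i,S).
\]

The submodules $W'$ with $W'\cap F_i=W_i$ and $W'+F_i=W+F_i$ form an affine space under $\Hom_A((W+F_i)/F_i,\,F_i/W_i)$. A map $u$ sends $W$ to
\[
W[u]=\{w+y\mid w\in W,\ y\in F_i,\ y+W_i=u(w+F_i)\}.
\]
For a function $f$ on $\mathcal S$, let $(\sP_if)(W)$ be the average of $f(W[\xi\eta])$ over all $\xi\in\Hom_A(S,F_i/W_i)$ and $\eta\in\Hom_A(W/W_i,S)$. Here $W/W_i$ is identified with $(W+F_i)/F_i$.

On each of the affine spaces, $\sP_i$ is a convolution operator. Its eigenvalue on the additive character attached to a linear form $\lambda$ is $q^{-\rho}$, where $\rho$ is the rank of the bilinear form $(\xi,\eta)\mapsto\lambda(\xi\eta)$. So $\sP_i$ is positive definite, and we may define the self-adjoint operator
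\[
\sB_i=\mu_i+\gamma_i+\log_q\sP_i ,
\]
in which $\mu_i$ and $\gamma_i$ act by multiplication. Both $\sP_0$ and $\sP_L$ are the identity. Hence
\begin{equation}\label{eq:ends}
\sB_L-\sB_0\ \text{ is multiplication by }\ \dim\Hom_A(S,F/W)-\dim\Hom_A(W,S).
\end{equation}

\subsection{Strata for one layer}

Fix $i$ with $1\le i\le L$, and let $\mm$ be the annihilator of $S$. Then $\mm=J+A(1-e)A$, where $e$ is an idempotent lifting the central idempotent of $A/J$ that belongs to $S$. For $W\in\mathcal S$ define
\[
W^-=\mm W+W_{i-1},\qquad W^+=\{x\in W+F_i\mid \mm x\subseteq W\}.
\]
These are submodules with $W^-\subseteq W\subseteq W^+$. The set of all $W'$ having the same pair $(W^-,W^+)$ is called the \emph{stratum} of $W$.

\begin{lemma}\label{lem:strata}
The module $W^+/W^-$ is a direct sum of copies of $S$. Identify its submodules with the subspaces of $E=\Hom_A(S,W^+/W^-)$. Let $E_1\subseteq E_2$ correspond to $W^-+(W^+\cap F_{i-1})$ and $W^-+(W^+\cap F_i)$. Then the stratum of $W$ corresponds to
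\[
X=\{U\in\Gr(E)\mid U\cap E_1=0,\ U+E_2=E\}.
\]
The operators $\sP_{i-1}$ and $\sP_i$ preserve the functions on the stratum, and act on them as $\sP_{E_1}$ and $\sP_{E_2}$. On these functions,
\begin{equation}\label{eq:difference}
\sB_i-\sB_{i-1}=\dim E_2/E_1-2\dim(U\cap E_2)+\log_q\sP_{E_2}-\log_q\sP_{E_1}.
\end{equation}
\end{lemma}

\begin{proof}
Put $Y=W^+\cap F_i$, so that $W^+=W+Y$. We have $JY\subseteq W\cap F_{i-1}=W_{i-1}$ and $(1-e)W^+=(1-e)W$. Therefore
\[
\mm W^++W_{i-1}=W^-,
\]
which proves the first assertion. The subspace corresponding to $W$ lies in $X$. Since $E_1$ and $E_2$ depend only on the pair $(W^-,W^+)$, the whole stratum is contained in $X$.

Conversely, let $W'$ correspond to a point of $X$. Then
\[
W'\cap F_{i-1}=W_{i-1},\qquad W'+Y=W^+,\qquad (1-e)W'=(1-e)W^+ .
\]
The second equality gives $JW'+W_{i-1}=JW^++W_{i-1}$. With the other two it follows that $W'^-=\mm W^++W_{i-1}=W^-$. Next, an element $y\in F_i$ satisfies $\mm y\subseteq W'$ if and only if $Jy\subseteq W_{i-1}$ and $(1-e)Ay\subseteq(1-e)W^+$. This condition does not depend on $W'$, so it says that $y\in Y$. Thus $W'^+=W'+Y=W^+$.

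Let $U$ correspond to $W$. The $S$-isotypic part of the socle of $F_i/W_i\simeq(W+F_i)/W$ is $W^+/W$. For $F_{i-1}/W_{i-1}$ it is the image of $W^+\cap F_{i-1}$. A map $W\to S$ vanishes on $W_{i-1}$ if and only if it vanishes on $W^-$. This gives identifications
\begin{align*}
\Hom_A(S,F_{i-1}/W_{i-1})&=E_1, & \Hom_A(W/W_{i-1},S)&=U^*,\\
\Hom_A(S,F_i/W_i)&=E_2/(U\cap E_2), & \Hom_A(W/W_i,S)&=(E/E_2)^*.
\end{align*}
The linear maps $(E/E_1)^*\to U^*$ and $E_2\to E_2/(U\cap E_2)$ are surjective. For either index, $W[\xi\eta]$ corresponds to $(1+\xi\eta)U$, where $\xi$ and $\eta$ are replaced by any preimages under these maps. This subspace again lies in $X$. The assertion about $\sP_{i-1}$ and $\sP_i$ follows.

Finally, the identifications give $\mu_{i-1}=\dim E_1$, $\gamma_{i-1}=\dim U$, $\mu_i=\dim E_2-\dim(U\cap E_2)$ and $\gamma_i=\dim E/E_2=\dim U-\dim(U\cap E_2)$. This yields \eqref{eq:difference}.
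\end{proof}

We now diagonalize \eqref{eq:difference}. Choose a decomposition $E=E_1\oplus C\oplus Q$ with $E_2=E_1\oplus C$. Apply Section~\ref{subsec:fourier} to $E_1\subseteq E$. The functions on $X$ are spanned by the $\varphi_{\theta,0,U''}$ with $U''+C=C\oplus Q$. Let $\overline C$ be the image of $C$ in $\overline E=\coker\theta$. The $\theta$-component of a function on $X$ is then a function on
\[
\{\overline U\in\Gr(\overline E)\mid\overline U+\overline C=\overline E\}.
\]
Apply Section~\ref{subsec:fourier} again, to $\overline C\subseteq\overline E$. The projection of $\overline U$ to $\overline E/\overline C$ is surjective, so only the subspace $V=\overline U\cap\overline C$ remains variable. We obtain a basis $\Phi_{\theta,\theta',V}$ of the functions on $X$, indexed by
\[
\theta:E_1\to C\oplus Q,\qquad\theta':\overline C\to\overline E/\overline C,\qquad V\in\Gr(\ker\theta').
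\]

\begin{lemma}\label{lem:eigen}
The function $\Phi_{\theta,\theta',V}$ is an eigenvector of $\sB_i-\sB_{i-1}$ with eigenvalue $\dim\ker\theta'-2\dim V$.
\end{lemma}

\begin{proof}
Put $\rho=\rank\theta$ and $\rho'=\rank\theta'$, and let $\sigma$ be the rank of the composite of $\theta$ with the projection to $Q$. By Lemma~\ref{lem:fourier}(c), $\sP_{E_1}$ acts on $\Phi_{\theta,\theta',V}$ by $q^{-\rho}$.

To compute $\sP_{E_2}$, take $\eta\in(E/E_2)^*$ and $\xi=\xi_1+\xi_C\in E_1\oplus C$. Then
\[
1+\xi\eta=(1+\xi_C\eta)(1+\xi_1\eta).
\]
The second factor acts on $\varphi_{\theta,0,U''}$ by the scalar $\psi(-\eta(\theta\xi_1))$. Its average over $\xi_1$ is $1$ if $\eta\theta=0$, and is $0$ otherwise. The functionals with $\eta\theta=0$ make up the proportion $q^{-\sigma}$ of all $\eta$, and they are precisely the elements of $(\overline E/\overline C)^*$. For such an $\eta$, the first factor is block diagonal and fixes $\theta$, so it acts on $\theta$-components through its action on $\overline E$. Thus $\sP_{E_2}$ acts on $\theta$-components as $q^{-\sigma}\sP_{\overline C}$. By Lemma~\ref{lem:fourier}(c) again, it acts on $\Phi_{\theta,\theta',V}$ by $q^{-\sigma-\rho'}$.

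We have $\dim(\im\theta\cap C)=\rho-\sigma$. Hence $\dim C=\dim\overline C+\rho-\sigma$, and $\dim(U\cap E_2)=\dim V+\rho-\sigma$ on the support of $\Phi_{\theta,\theta',V}$. By \eqref{eq:difference} the eigenvalue is
\[
(\dim\overline C+\rho-\sigma)-2(\dim V+\rho-\sigma)-(\sigma+\rho')+\rho=\dim\overline C-\rho'-2\dim V.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:finite}}

Since $\soc F=\soc M$, Lemma~\ref{lem:generic} gives a $g$-generic character $\kappa$ of $\Aut_A(F)$. We first show that
\begin{equation}\label{eq:operatorbound}
|\langle f,(\sB_i-\sB_{i-1})f\rangle|\le4g\,\langle f,f\rangle
\end{equation}
for every $\kappa$-equivariant function $f$ on $\mathcal S$ and every $i$.

The operator preserves the functions on each stratum, so we may consider the restriction of $f$ to one stratum $X$. Let $R\subseteq\End_A(F)$ be the subalgebra preserving $W^-$ and $W^+$. It acts on $E$ and preserves $E_1$ and $E_2$. The restriction of $f$ is $\kappa$-equivariant for $R^\times$. Suppose that $\Phi_{\theta,\theta',V}$ occurs in it with nonzero coefficient. The algebra $R_\theta$ acts on $\overline E$ and preserves $\overline C$, so we may put
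\[
R'=(R_\theta)_{\theta'},\qquad \chi=c_{\theta^{\oplus n}}\,c_{\theta'^{\oplus n}}.
\]
Two applications of Corollary~\ref{cor:component}, together with \eqref{eq:corner}, show that $V\in\Gr(\ker\theta')$ is $\chi_1\kappa$-good for $R'^\times$.

We claim that the problem $(R',\chi;\ker\theta')$ is small. Let $X_n\subseteq\Gr(E^n)$ be defined like $X$, using $E_1^n$ and $E_2^n$. By the converse part of Corollary~\ref{cor:component}, applied twice, every $\chi$-equivariant function on $\Gr((\ker\theta')^n)$ is the $(\theta^{\oplus n},\theta'^{\oplus n})$-component of a $\GL_n(R)$-invariant function on $X_n$. So the number of $\chi$-good orbits is at most the number of $\GL_n(R)$-orbits on $X_n$.

By Lemma~\ref{lem:strata} for $F^n$, the set $X_n$ is the stratum of $W^n$. An automorphism of $F^n$ that carries one point of this stratum to another must preserve $(W^-)^n$ and $(W^+)^n$, and so lies in $\GL_n(R)$. Moreover, isomorphic submodules of the injective module $F^n$ are conjugate under $\Aut_A(F^n)$. Different $\GL_n(R)$-orbits on $X_n$ therefore consist of nonisomorphic submodules of $F^n$. The claim now follows from the hypothesis.

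Proposition~\ref{prop:subspace} gives $|\dim\ker\theta'-2\dim V|\le4g$. By Lemma~\ref{lem:eigen}, $f$ is a linear combination of eigenvectors of the self-adjoint operator $\sB_i-\sB_{i-1}$ with eigenvalues in $[-4g,4g]$. This proves \eqref{eq:operatorbound}.

Let $B\subseteq\End_A(F)$ be the subalgebra preserving $M$. Restriction $B\to\End_A(M)$ is surjective. Its kernel is nilpotent, since $M$ is essential in $F$. So $B$ is local with residue field $k$, and $M$ is $\kappa$-good by Lemma~\ref{lem:generic}. Let $f\ne0$ be a $\kappa$-equivariant function supported on the orbit of $M$. Since $\Hom_A(S,F/M)\simeq\Ext^1_A(S,M)$, formula \eqref{eq:ends} gives
\[
(\sB_L-\sB_0)f=\delta(S,M)f.
\]
Summing \eqref{eq:operatorbound} over $i=1,\dots,L$, we obtain $|\delta(S,M)|\le4Lg$.\qed

\subsection{An elementary count}

The next estimate is weaker for large modules, but it does not involve $g(M)$.

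\begin{proposition}\label{prop:crude}
Put $\delta=\delta(S,M)$ and $\nu=\nu(S,M)$, and let $m\ge1$. There are at least $q^{mn\delta-n^2-\nu m^2}$ isomorphism classes of $A$-modules of dimension $n\dim M+\nu m\dim S$.
\end{proposition}

\begin{proof}
We count modules over the polynomial ring $A[T]$ on which $T$ acts nilpotently. An $A$-module has no more nilpotent endomorphisms than automorphisms. Hence the number of isomorphism classes of $A$-modules of a given dimension is at least $\sum_Z|\Aut Z|^{-1}$, summed over the isomorphism classes of such $A[T]$-modules $Z$ of that dimension.

Let $V=(k[T]/(T^\nu))^m$ and $N=S\otimes_kV$. Let $\mathcal M$ be the set of isomorphism classes of $A[T]$-modules obtained from $M^n$ by letting $T$ act through an element of $M_n(\rad\End_A(M))$. Then
\[
\sum_{Y\in\mathcal M}|\Aut Y|^{-1}=|\GL_n(k)|^{-1}\ge q^{-n^2}.
\]
For $Y\in\mathcal M$ there is an exact sequence
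\begin{multline*}
0\to\Hom_{A[T]}(N,Y)\to\Hom_A(N,Y)\to\Hom_A(N,Y)\\
\to\Ext^1_{A[T]}(N,Y)\to\Ext^1_A(N,Y)\to\Ext^1_A(N,Y),
\end{multline*}
in which the two endomorphisms are given by the commutator with $T$. The kernel of the last map is $\Hom_{k[T]}(V,\Ext^1_A(S,Y))$, and $T^\nu$ annihilates $\Ext^1_A(S,Y)$. Hence
\[
\dim\Ext^1_{A[T]}(N,Y)-\dim\Hom_{A[T]}(N,Y)=mn\dim\Ext^1_A(S,M).
\]
Let $P(Z,Y)$ be the number of epimorphisms $Z\to N$ with kernel isomorphic to $Y$. Riedtmann's formula \cite{Riedtmann} reads
\[
\sum_Z\frac{P(Z,Y)}{|\Aut Z|}=\frac{|\Ext^1_{A[T]}(N,Y)|}{|\Hom_{A[T]}(N,Y)|\,|\Aut Y|}.
\]
If $P(Z,Y)\neq0$ for some $Y\in\mathcal M$, then
\[
\dim\Hom_{A[T]}(Z,N)\le\dim\End_{A[T]}(N)+\dim\Hom_{A[T]}(Y,N)\le\nu m^2+mn\dim\Hom_A(M,S).
\]
Since $\sum_YP(Z,Y)\le|\Hom_{A[T]}(Z,N)|$, summing Riedtmann's formula over $Y\in\mathcal M$ gives the result.
\end{proof}

\section{The algebraically closed case}\label{sec:closed}

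\subsection{The estimates for tame algebras}

Let $A$ be a tame algebra over an algebraically closed field.

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Choose an even integer $n>4\dim I(M)$, and put $N=n\dim I(M)$, so that $N<n^2/4$. Apply Lemma~\ref{lem:specialize}. The integer $s(M_0)/g(M_0)$ is prime to the characteristic of $k_0$, so it divides $q-1$ for arbitrarily large extensions $\FF_q$ of $k_0$. Over such a field with $q$ large, there are fewer than $q^{n^2/4}$ isomorphism classes of modules of dimension at most $N$. Proposition~\ref{prop:finite} applies.
\end{proof}

\begin{lemma}\label{lem:sqrt}
For $S$ simple and $M$ indecomposable, $\delta(S,M)\le2\sqrt{\nu(S,M)}$.
\end{lemma}

\begin{proof}
Write $\delta$ and $\nu$ for these numbers, and suppose that $\delta>2\sqrt\nu$. Put $n=2\nu j$ and $m=\delta j$. The exponent in Proposition~\ref{prop:crude} is $j^2\nu(\delta^2-4\nu)\ge j^2$, while the dimension $N=n\dim M+\nu m\dim S$ is linear in $j$. Choose $j$ with $j^2>N$. Then Proposition~\ref{prop:crude} contradicts Lemma~\ref{lem:specialize}(ii).
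\end{proof}

By \eqref{eq:deltatop}, Theorem~\ref{thm:estimate}, Lemma~\ref{lem:sqrt} and Theorem~\ref{thm:CB}, the algebra $A$ has the following three properties. Here $c$ is a constant depending only on $A$, and $X$ is any indecomposable module. The factor $d(X)$ equals $1$ for now, and is included for use in Section~\ref{sec:base}.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item $|t(\tau^{-1}X)-t(X)|\le c\,d(X)\,g(X)$.
\item $t(\tau^{-1}X)-t(X)\le c\,d(X)\sqrt{\dim X}$.
\item For each $N$, only finitely many indecomposable modules of dimension at most $N$ are not isomorphic to their translates.
\end{enumerate}

\subsection{Shapes of components}

\begin{proposition}\label{prop:shapes}
Let $A$ be an algebra over any field satisfying \textup{(T1)--(T3)}. Let $\mathcal C$ be a regular component of $\Gamma_A$, or let $A$ be self-injective and $\mathcal C$ an infinite component of its stable Auslander--Reiten quiver. Then $\mathcal C$ is a stable tube, or $\mathcal C\simeq\ZZ\Delta$ with $\Delta$ Euclidean or one of $A_\infty^\infty$, $B_\infty$, $C_\infty$, $D_\infty$. If $\mathcal C$ is regular, then $\Delta$ is not Euclidean.
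\end{proposition}

\begin{proof}
By Section~\ref{subsec:AR} we may assume that $\mathcal C\simeq\ZZ\Delta$. Call a mesh of $\mathcal C$ \emph{clean} if its almost split sequence has no projective middle summand and no simple end term. All but finitely many meshes are clean, and $t$, $s$ and $\dim$ are additive on clean meshes.

\emph{Step 1: $\Delta$ is Dynkin, Euclidean or infinite Dynkin.}
By (T2) and \eqref{eq:topbound}, the sequence $\sqrt{t(\tau^{-n}X)}$ has increments bounded above, for each $X\in\mathcal C$. So $\dim\tau^{-n}X=O(n^2)$ as $n\to\infty$.

Let $\mathcal T$ be the universal covering tree of the valued graph underlying $\Delta$. The covering $\ZZ\mathcal T\to\mathcal C$ gives modules $X(v,n)$, where $v\in\mathcal T$ and $n$ has the parity of the distance from $v$ to a base vertex, such that $\tau^{-1}X(v,n)=X(v,n+2)$. The almost split sequences give
\[
\dim X(v,n-1)+\dim X(v,n+1)\ge\sum_wm(v,w)\dim X(w,n),
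\]
where the multiplicities $m(v,w)$ are given by the valuation.

Suppose that $\mathcal T$ has a finite subtree $\Theta$ that is neither Dynkin nor Euclidean. Then there are positive numbers $x_v$, $v\in\Theta$, and a number $\lambda>2$ such that $\sum_{v\in\Theta}x_vm(v,w)=\lambda x_w$ for all $w\in\Theta$. Put $y_n=\sum_vx_v\dim X(v,n)$, summing over the vertices of $\Theta$ of the appropriate parity. Then $y_{n-1}+y_{n+1}\ge\lambda y_n$, and the $y_n$ are bounded below by a positive constant. The sequence cannot decrease forever, since it would then have a positive limit. Once $y_{n}\le y_{n+1}$, all later terms grow by a factor of at least $\lambda-1>1$. This contradicts the quadratic bound.

So $\mathcal T$ is Dynkin, Euclidean or infinite Dynkin \cite{HPR}. If $\Delta$ is not a tree, then $\mathcal T$ has an automorphism of infinite order. In that case $\mathcal T=A_\infty^\infty$ and $\Delta$ is a cycle with trivial valuation, which is Euclidean.

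\emph{Step 2: finite diagrams.}
Let $\Delta$ be finite. Where $\dim$ is additive, its values on consecutive sections are related by a Coxeter transformation $\Psi$. If $\Delta$ is Dynkin, then $\Psi$ has finite order, so dimensions are bounded far to the right. This contradicts (T3). Suppose that $\Delta$ is Euclidean and $\mathcal C$ is regular. By \cite{DR} there are $r\ge1$, a positive vector $y$ and a linear form $\partial$ with $\Psi^{rn}x=x+n\,\partial(x)y$ for all $x$ and all $n\in\ZZ$. Dimensions are positive on all sections, so $\partial$ vanishes on the vector of dimensions. Thus dimensions are bounded, again contradicting (T3).

\emph{Step 3: $\Delta\neq A_\infty$.}
Suppose that $\mathcal C\simeq\ZZ A_\infty$. Label its vertices $X[a,b]$, $a\le b$, so that the meshes are
\[
X[a,b]\longrightarrow X[a,b+1]\oplus X[a+1,b]\longrightarrow X[a+1,b+1],
\]
where $X[a+1,a]=0$. Put $X_a=X[a,a]$. After shifting the labels, we may assume that all meshes with $a\ge0$ are clean. For $0\le a\le b$ we then have
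\[
t(X[a,b])=\sum_{j=a}^bt(X_j),\qquad s(X[a,b])=\sum_{j=a}^bs(X_j).
\]
The valuation is trivial, so $d$ has a constant value $d_0$ on $\mathcal C$.

Let $b\ge1$. The socle dimensions of $X[0,b]$ and $X[1,b]$ differ by $s(X_0)>0$. Hence there is $a\in\{0,1\}$ with $g(X[a,b])\le s(X_0)$. By (T1),
\[
t(X_{b+1})-t(X_a)=t(\tau^{-1}X[a,b])-t(X[a,b])\le c\,d_0\,s(X_0).
\]
So the modules $X_b$, $b\ge0$, have bounded tops, and hence bounded dimensions. They are pairwise nonisomorphic and none is isomorphic to its translate. This contradicts (T3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:shapes}. Over an algebraically closed field all valuations are symmetric, so $B_\infty$ and $C_\infty$ do not occur.
\end{proof}

\subsection{Growth of translates}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
By duality and \eqref{eq:topbound}, it is enough to show that $t(\tau^{-n}M)=O(n)$ as $n\to\infty$. In characteristic zero this follows at once from (T1).

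Let $A$ be self-injective and $M$ nonprojective. The endomorphisms of $\tau^{-n}M$ act on $\Ext^1_A(S,\tau^{-n}M)$ through the stable endomorphism algebra, which is isomorphic to that of $M$. So $\nu(S,\tau^{-n}M)$ is bounded independently of $n$. Lemma~\ref{lem:sqrt} and \eqref{eq:deltatop} give the linear bound. Since $\tau$ is the composite of $\Omega^2$ and the Nakayama autoequivalence, the syzygies of every module grow at most linearly. This says that the complexity is at most two.

Finally, let $M$ lie in a regular component that is not a tube. If the component is $\ZZ A_\infty^\infty$, label its vertices $X(i,j)$, $i,j\in\ZZ$, so that the meshes are
\[
X(i,j)\longrightarrow X(i+1,j)\oplus X(i,j+1)\longrightarrow X(i+1,j+1).
\]
If it is $\ZZ D_\infty$, use the same labels for $i<j$, and let $X(i,i)$ be the direct sum of the two corresponding modules in the boundary orbits. We may assume that the meshes with $i,j\ge0$ are clean, and we work in this range. By additivity, the differences
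\[
\alpha_i=t(X(i+1,j))-t(X(i,j)),\qquad\beta_j=t(X(i,j+1))-t(X(i,j))
\]
depend only on the indicated index. Define $\alpha'_i$ and $\beta'_j$ in the same way from $s$. For $\ZZ D_\infty$, the boundary meshes give $\alpha_i=\beta_i$ and $\alpha_i'=\beta_i'$.

Some $\alpha'_i$ is nonzero. Otherwise $s$ would be constant along an infinite sectional path, contrary to \eqref{eq:topbound} and (T3). Fix such an $i$. For each $j>i+1$, one of the modules $X(i,j)$ and $X(i+1,j)$ has $g\le|\alpha'_i|$. Applying (T1) to it gives
\[
|\beta_j|\le c\,|\alpha_i'|+|\alpha_i|+|\alpha_{i+1}|.
\]
So the $\beta_j$ are bounded, and by symmetry so are the $\alpha_i$. Hence $t(X(i+n,j+n))=O(n)$, as required.
\end{proof}

\section{Separable base change}\label{sec:base}

\begin{proof}[Proof of Theorem~\ref{thm:perfect}]
Put $K=\kbar$ and write $X_K=K\otimes_kX$. By Proposition~\ref{prop:shapes}, it suffices to check (T1)--(T3) for $A$. They hold for the tame algebra $A_K$.

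Since $k$ is perfect, $\rad A_K=K\otimes_kJ$. So scalar extension commutes with tops, socles, $\tau$ and $\tau^{-1}$. We use two further facts. Scalar extension commutes with the radical of the module category \cite[Lemma~5.2]{CT}. For indecomposable $X$, the indecomposable summands of $X_K$ are conjugate under the Galois group of $K/k$ \cite[Lemma~5.5]{CT}.

Let $X$ be indecomposable, and write $X_K=Y_1\oplus\dots\oplus Y_r$ with each $Y_j$ indecomposable. By the first fact, the semisimple quotient of $\End_{A_K}(X_K)$ has dimension $d(X)$, so $r\le d(X)$. By the second, $s(Y_j)=s(X)/r$, so $g(Y_j)\le g(X)$. Adding the inequalities (T1) and (T2) for $Y_1,\dots,Y_r$ gives (T1) and (T2) for $X$.

If $X$ and $X'$ are nonisomorphic indecomposable modules, then every map $X_K\to X'_K$ is radical, by the first fact. So $X_K$ and $X'_K$ have no common indecomposable summand. In particular, if $\tau X\not\simeq X$, then no indecomposable summand of $X_K$ is isomorphic to its translate. A failure of (T3) for $A$ would therefore give a failure of (T3) for $A_K$. This completes the proof.
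\end{proof}

\begin{thebibliography}{CBV04}

\bibitem[ARS95]{ARS}
M.~Auslander, I.~Reiten, and S.~O.~Smal{\o},
\emph{Representation Theory of Artin Algebras},
Cambridge Studies in Advanced Mathematics, vol.~36, Cambridge University Press, 1995.

\bibitem[BS10]{BS}
P.~A.~Bergh and {\O}.~Solberg,
Relative support varieties,
\emph{Q. J. Math.} \textbf{61} (2010), 171--182.

\bibitem[BR87]{BR}
M.~C.~R.~Butler and C.~M.~Ringel,
Auslander--Reiten sequences with few middle terms and applications to string algebras,
\emph{Comm. Algebra} \textbf{15} (1987), 145--179.

\bibitem[CT26]{CT}
W.~Chang and Q.~Tang,
Infinitely many components in Auslander--Reiten quivers of representation-infinite algebras over perfect fields,
preprint, arXiv:2607.24466, 2026.

\bibitem[CB88]{CB}
W.~W.~Crawley-Boevey,
On tame algebras and bocses,
\emph{Proc. Lond. Math. Soc.} (3) \textbf{56} (1988), 451--483.

\bibitem[CBR92]{CBR}
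W.~W.~Crawley-Boevey and C.~M.~Ringel,
Algebras whose Auslander--Reiten quivers have large regular components,
\emph{J. Algebra} \textbf{153} (1992), 494--516.

\bibitem[CBV04]{CBV}
W.~Crawley-Boevey and M.~Van den Bergh,
Absolutely indecomposable representations and Kac--Moody Lie algebras,
\emph{Invent. Math.} \textbf{155} (2004), 537--559.

\bibitem[DR76]{DR}
V.~Dlab and C.~M.~Ringel,
Indecomposable representations of graphs and algebras,
\emph{Mem. Amer. Math. Soc.} \textbf{6} (1976), no.~173.

\bibitem[D80]{Drozd}
Yu.~A.~Drozd,
Tame and wild matrix problems,
in \emph{Representation Theory II}, Lecture Notes in Mathematics, vol.~832, Springer, 1980, pp.~242--258.

\bibitem[E95]{Erdmann}
K.~Erdmann,
On Auslander--Reiten components for group algebras,
\emph{J. Pure Appl. Algebra} \textbf{104} (1995), 149--160.

\bibitem[ES92]{ES}
K.~Erdmann and A.~Skowro\'nski,
On Auslander--Reiten components of blocks and self-injective biserial algebras,
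\emph{Trans. Amer. Math. Soc.} \textbf{330} (1992), 165--189.

\bibitem[F07]{Farnsteiner}
R.~Farnsteiner,
Tameness and complexity of finite group schemes,
\emph{Bull. Lond. Math. Soc.} \textbf{39} (2007), 63--70.

\bibitem[FW11]{FW}
J.~Feldvoss and S.~Witherspoon,
Support varieties and representation type of self-injective algebras,
\emph{Homology Homotopy Appl.} \textbf{13} (2011), no.~2, 197--215.

\bibitem[GP99]{GP}
C.~Geiss and J.~A.~de la Pe\~na,
Auslander--Reiten components for clans,
\emph{Bol. Soc. Mat. Mexicana} (3) \textbf{5} (1999), 307--326.

\bibitem[HPR80]{HPR}
D.~Happel, U.~Preiser, and C.~M.~Ringel,
Vinberg's characterization of Dynkin diagrams using subadditive functions with application to $D\mathrm{Tr}$-periodic modules,
in \emph{Representation Theory II}, Lecture Notes in Mathematics, vol.~832, Springer, 1980, pp.~280--294.

\bibitem[HLR13]{HLR}
T.~Hausel, E.~Letellier, and F.~Rodriguez-Villegas,
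Arithmetic harmonic analysis on character and quiver varieties II,
\emph{Adv. Math.} \textbf{234} (2013), 85--128.

\bibitem[H00]{Hua}
J.~Hua,
Counting representations of quivers over finite fields,
\emph{J. Algebra} \textbf{226} (2000), 1011--1033.

\bibitem[K83]{Kac}
V.~G.~Kac,
Root systems, representations of quivers and invariant theory,
in \emph{Invariant Theory}, Lecture Notes in Mathematics, vol.~996, Springer, 1983, pp.~74--108.

\bibitem[KZ11]{KZ}
O.~Kerner and D.~Zacharia,
Auslander--Reiten theory for modules of finite complexity over self-injective algebras,
\emph{Bull. Lond. Math. Soc.} \textbf{43} (2011), 44--56.

\bibitem[L93]{Liu}
S.~Liu,
Semi-stable components of an Auslander--Reiten quiver,
\emph{J. Lond. Math. Soc.} (2) \textbf{47} (1993), 405--416.

\bibitem[Ric90]{Rickard}
J.~Rickard,
The representation type of self-injective algebras,
\emph{Bull. Lond. Math. Soc.} \textbf{22} (1990), 540--546.

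\bibitem[Rie94]{Riedtmann}
C.~Riedtmann,
Lie algebras generated by indecomposables,
\emph{J. Algebra} \textbf{170} (1994), 526--546.

\bibitem[Rin78]{Ringel}
C.~M.~Ringel,
Finite dimensional hereditary algebras of wild representation type,
\emph{Math. Z.} \textbf{161} (1978), 235--255.

\bibitem[Z91]{Zhang}
Y.~Zhang,
The structure of stable components,
\emph{Canad. J. Math.} \textbf{43} (1991), 652--672.

\end{thebibliography}

\end{document}
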